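\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Typical minimizing measures of smooth observables]{Typical minimizing measures of smooth observables: periodic orbits and balanced Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study weighted ergodic optimization for uniformly hyperbolic systems in any dimension, with a H\"older weight and observables of any finite smoothness. We prove that the minimizing measure of a prevalent observable is unique, and is carried either by a periodic orbit or by a \emph{balanced} Cantor set. Such a set is linearly recurrent and has an odometer as a factor.

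This alternative is optimal: for a suitable H\"older weight, any given balanced set is minimizing on an open set of Lipschitz observables. Hence weighted typical periodic optimization fails in the Lipschitz, $C^r$, $C^\infty$ and analytic classes, already for the doubling map. For H\"older observables we locate the exact ratio of exponents at which it breaks down.
\end{abstract}

\maketitle

\section{Introduction}

\noindent{\bf Context and motivation:}
Let $T$ be a map of a compact space, $u$ an observable and $\psi$ a positive weight. Ergodic optimization asks which invariant measures $\nu$ minimize $\int u\,d\nu/\int\psi\,d\nu$. Two conjectures guide the subject. The Meta-Conjecture (see \cite{Bochi}) predicts that, for chaotic $T$ and typical regular $u$, these measures have low complexity. The Typical Periodic Optimization (TPO) Conjecture of Hunt and Ott \cite{HO} and of Yuan and Hunt \cite{YH} predicts that they are periodic.

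Morris \cite{Mo} proved that generic H\"older observables have minimizing measures of zero entropy, and Contreras \cite{Co} proved periodicity for expanding maps. Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ} proved weighted TPO for all uniformly hyperbolic systems, with H\"older or $C^1$ observables. Their weight has the same H\"older exponent as the observable, and is Lipschitz in the $C^1$ case. On shift spaces, typicality in the sense of prevalence was obtained in \cite{BZ,DLZ}, and for Lipschitz observables by Hao, Koval and Li \cite{HKL}.

The published results above $C^1$ that we know of concern expanding maps with constant weight. Zero entropy is treated in \cite{GS,Zh}. Gao, Shen and Zhang \cite{GSZ} proved TPO in every smooth class for analytic expanding circle maps. In particular they answered negatively Question 4.3 of \cite{HLMXZ}, which asks whether the doubling map has an open set of smooth observables without periodic minimizing measures. In the other direction, TPO is known to fail for certain shifts not of finite type \cite{HJXZ1,HJXZ2}.

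The weights of multifractal analysis, such as the unstable Jacobian, are in general only H\"older even when $T$ is smooth. We therefore allow the observable to be smoother than the weight. In this setting we determine exactly which measures can be typically minimizing.

\medskip
\noindent{\bf Summary of the main result:}
Let $T$ be an Axiom A diffeomorphism or an expanding map of a compact manifold of any dimension. Balanced sets are defined in Section \ref{S:set}.

\medskip
\noindent{\bf Theorem A:} {\em Fix a H\"older weight and $0<r<\infty$. A prevalent $C^r$ observable has a unique minimizing measure, and its support is balanced. A balanced set is either a periodic orbit or a linearly recurrent Cantor set with an odometer factor.}

\medskip
\noindent{\bf Theorem B:} {\em For each balanced set there is a H\"older weight for which it supports the only minimizing measure of every observable in a Lipschitz neighbourhood of the constant $1$. Infinite balanced sets exist whenever the non-wandering set is infinite.}

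\medskip
Theorem A establishes the Meta-Conjecture for these systems in every finite smoothness, with linear complexity in place of zero entropy. Theorem B shows that its conclusion cannot be improved. It disproves TPO for H\"older weights, and answers the weighted form of Question 4.3 of \cite{HLMXZ} positively.

The two regimes are separated by a number $\rho_*(T)\in(2,\infty)$. For $\gamma$-H\"older weights and $\alpha$-H\"older observables, TPO always holds when $1\le\alpha/\gamma<\rho_*(T)$, and fails for some weight when $\alpha/\gamma>\rho_*(T)$. The H\"older case of \cite{HLMXZ} is $\alpha/\gamma=1$.

We do \emph{not} settle the Yuan--Hunt conjecture for constant weight in all smooth classes. For that weight our results give periodicity for $r<\rho_*(T)$, and for larger $r$ only the alternative of Theorem A.

\medskip
\noindent{\bf Remarks on the techniques of the proof:}
We do not look for one good periodic orbit. We show instead that, after a random perturbation, all short and nearly minimizing periodic orbits have almost the same statistics. The use of random series comes from \cite{BZ,DLZ}, and a closely related principle of equal concentrations appears in \cite{HKL}. The short orbits are supplied by the lemma of Bressaud and Quas \cite{BQ}.

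Since the statistics of short orbits are fractions with small denominators, they must then agree exactly. The resulting property is a quantitative form of the statement that every locally constant function is a coboundary plus a constant; see \cite{DP} for this language. We show that it forces a cyclic structure whose period grows linearly with the scale. The lower bound on $\rho_*(T)$ comes from the doubling of this period, an echo of the period-halving argument of \cite{HLMXZ}. Conversely, the same property hides a balanced set from all sufficiently regular perturbations.

\medskip
\noindent{\bf Organization of the paper:}
Section \ref{S:set} contains the setting and the precise statements, and Section \ref{S:proof} the proofs. Section \ref{S:disc} discusses $C^\infty$ observables and what remains open. Appendix \ref{S:app} proves a Liv\v{s}ic-type lemma.

\section{Settings and results}\label{S:set}

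Let $M$ be a compact smooth Riemannian manifold and $X\subset M$ a compact set. We assume that $T:X\to X$ is Lipschitz and has the \emph{Anosov shadowing property} of \cite{HLMXZ}. That is, there are $\lambda,\delta,C_0,L>0$ such that:
\begin{itemize}
\item[(A1)] If $d(T^ix,T^iy)\le\delta$ for $0\le i\le n$, then for these $i$
$$d(T^ix,T^iy)\le C_0e^{-\lambda\min(i,n-i)}\big(d(x,y)+d(T^nx,T^ny)\big).$$
\item[(A2)] If $\eta\le\delta$ and $d(Tx_i,x_{i+1})\le\eta$ for all $i\in\mathbb Z/n$, then there is $y=T^ny$ with $d(T^iy,x_i)\le L\eta$ for all $i$.
\end{itemize}
These hold for expanding maps, and for Axiom A diffeomorphisms restricted to the non-wandering set. Fix $\Lambda\ge\max(1,\lambda)$ such that $T$ is $e^\Lambda$-Lipschitz.

We write $\nu(u)=\int u\,d\nu$, and $[u]_\alpha$ for the $\alpha$-H\"older seminorm. A \emph{weight} is a positive continuous function $\psi$ on $X$. Put
$$\beta(u)=\min_\nu\ \nu(u)/\nu(\psi),$$
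where $\nu$ ranges over invariant probability measures. A measure attaining the minimum is \emph{minimizing}. The invariant probability on a periodic orbit $\cO$ is denoted by $\mu_\cO$.

For non-integer $r$, $C^r(M)$ is the usual H\"older space. For integer $r$ it may be read as either $C^r$ or $C^{r-1,1}$. A Borel subset of this space is \emph{shy} if some compactly supported probability measure gives zero mass to all its translates. A set is \emph{prevalent} if its complement lies in a shy set. Countable unions of shy sets are shy, and prevalent sets are dense \cite{HSY}.

Let $K\subset X$ be a minimal set and $b\ge0$. Two points of $K$ are in the same \emph{atom} of the partition $\cP(b)$ if they are joined by a chain in $K$ with steps at most $e^{-b}$. There are finitely many atoms, at mutual distance greater than $e^{-b}$. Let $G(b)$ be the directed graph on $\cP(b)$ with an edge $Q\to Q'$ whenever $TQ\cap Q'\neq\emptyset$. By minimality it is strongly connected.

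\begin{defn}
Let $\rho\ge1$. A minimal set $K$ is \emph{$\rho$-balanced} if it has box dimension zero and, for all large $b$ and all $Q\in\cP(b)$, every closed walk in $G(\rho b)$ spends the same proportion of its time inside $Q$. It is \emph{balanced} if this holds for some $\rho$. We let $\rho_*(T)$ be the infimum of the $\rho$ for which $X$ contains an infinite $\rho$-balanced set.
\end{defn}

A $\rho$-balanced set is $\rho'$-balanced for $\rho'\ge\rho$. Every walk in a finite graph is made of cycles and a path of bounded length. Hence a balanced set carries a unique invariant probability $\mu_K$, and the proportion in the definition equals $\mu_K(Q)$.

A \emph{labelling} of $K$ is a finite clopen partition with the following property: for some $n_0$, points $x,y\in K$ whose orbits have equal labels at times $0,\dots,2n_0$ satisfy $d(T^{n_0}x,T^{n_0}y)\le\delta$. For example, any clopen partition into sets of diameter at most $\delta$ is a labelling. We call $K$ \emph{linearly recurrent} if, for each labelling, there is $C$ such that every label word of length $n$ occurs in every label word of length $Cn$. The number of words of length $n$ is then at most $Cn$.

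A \emph{horseshoe} is a compact set $H=T^qH$ such that $H,TH,\dots,T^{q-1}H$ are disjoint and $T^q|_H$ is conjugate to the one-sided or two-sided full shift on two symbols. It is classical that expanding maps, and Axiom A diffeomorphisms with infinite non-wandering set, have horseshoes.

\begin{thm}\label{T:main}
Let $0<\gamma\le1$.
\begin{itemize}
\item[I)] Let $\psi\in C^{0,\gamma}(X)$ be a weight and $\gamma\le r<\infty$. For a prevalent $u\in C^r(M)$ the minimizing measure is unique. Its support is $\rho$-balanced for every $\rho>r/\gamma$.
\item[II)] An infinite balanced set is linearly recurrent and has an infinite odometer as a factor. Moreover $\rho_*(T)\ge2+\ve$, where $\ve>0$ depends only on $\Lambda/\lambda$.
\item[III)] Let $K$ be $\rho$-balanced and $\gamma\rho<\alpha\le1$. Let $\psi=1-\kappa\, d(\cdot,K)^\gamma$, with $\kappa>0$ small enough that $\psi>0$. There is $C$ such that $\mu_K$ is the only minimizing measure of every $u\in C^{0,\alpha}(X)$ with $\mu_K(u)>C[u]_\alpha$.
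\item[IV)] If $X$ contains a horseshoe, then $\rho_*(T)<\infty$. For the doubling map, $\rho_*(T)\le125$.
\end{itemize}
\end{thm}

Theorems A and B follow; for Theorem A, decrease $\gamma$ if it exceeds $r$.

\begin{cor}\label{C:thr}
Let $0<\gamma\le1$ and $\gamma\le r\le\infty$.
\begin{itemize}
\item[(a)] Suppose $r<\gamma\rho_*(T)$. For every weight in $C^{0,\gamma}(X)$, an open, dense and prevalent set of $u\in C^r(M)$ have a unique minimizing measure, which is periodic.
\item[(b)] Suppose $\min(r,1)>\gamma\rho_*(T)$. For some weight in $C^{0,\gamma}(X)$, a non-empty open set of $u\in C^r(M)$ have no periodic minimizing measure.
\end{itemize}
\end{cor}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

Constants denoted by $C$ may change from line to line. They never depend on the scale parameters $n$, $b$, $k$.

For a minimal set $K$, let $p(b)$ be the number of atoms of $\cP(b)$ and $\Delta(b)$ their largest diameter. If $K$ has box dimension zero, it is covered by $e^{o(b)}$ sets of diameter at most $e^{-b}$, each contained in one atom. Therefore
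\begin{equation}\label{E:thin}
p(b)=e^{o(b)},\qquad \Delta(b)\le e^{-b+o(b)}.
\end{equation}

\subsection{Proof of Part I)}
For an invariant probability $\nu$, put $\tilde\nu=\nu/\nu(\psi)$. Define its \emph{excess} by $\mathrm{ex}(\nu)=\tilde\nu(u)-\beta(u)$.

For each $n\ge1$ fix a smooth partition of unity $\{\chi_{n,j}\}_j$ on $M$ with at most $Ce^{n\dim M}$ elements. We require that the supports have diameter at most $e^{-n}$, that their overlap is bounded independently of $n$, and that $\|\chi_{n,j}\|_{C^s}\le C_se^{sn}$ for all $s$.

The proof has two steps.
\begin{itemize}
\item[Step 1.] For prevalent $u$, short periodic orbits of small excess have almost the same statistics as a minimizing measure.
\item[Step 2.] This approximate equality improves to an exact one.
\end{itemize}

\begin{prop}\label{P:random}
There is a prevalent set $\mathfrak G\subset C^r(M)$ with the following property. For $u\in\mathfrak G$ and $r'>r$ there is $\theta>0$ such that, for all large $n$,
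\begin{equation}\label{E:stat}
\sum_j\big|\mu_\cO(\chi_{n,j})-\mu(\chi_{n,j})\big|\le e^{-3\theta n}
\end{equation}
for every minimizing measure $\mu$ and every periodic orbit $\cO$ with $\sharp\cO\le e^{\theta n}$ and $\mathrm{ex}(\mu_\cO)\le e^{-r'n}$.
\end{prop}

\begin{prop}\label{P:bal}
If $u\in\mathfrak G$, the minimizing measure is unique and its support is $\rho$-balanced for every $\rho>r/\gamma$.
\end{prop}

\subsubsection{Proof of Proposition \ref{P:random}}
Let $a_n=n^{-3}e^{-rn}$. Let $\omega_{n,j}$ be independent with density $\frac12e^{-|t|}$, and set
$$\xi=\sum_n a_n\sum_j\omega_{n,j}\chi_{n,j}.$$
For large $B$, almost surely $|\omega_{n,j}|\le Bn$ for all but finitely many $(n,j)$, so the series converges in $C^r(M)$. The event that this bound holds for all $(n,j)$ has positive probability, and on it $\xi$ ranges over a compact set. Hence a Borel set $\mathfrak G$ is prevalent as soon as, for every $u_0$, we have $u_0+\xi\in\mathfrak G$ almost surely.

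The function $\beta$ is continuous, concave and monotone. Let $D_{n,j}(u)$ be the right derivative at $0$ of $t\mapsto\beta(u+t\chi_{n,j})$. It is a Borel function of $u$. Since $\beta(u+t\chi_{n,j})\le\tilde\nu(u)+t\tilde\nu(\chi_{n,j})$ for all $t$, concavity gives
\begin{equation}\label{E:conc}
0\le D_{n,j}(u)\le\tilde\mu(\chi_{n,j}),\qquad
\tilde\nu(\chi_{n,j})\le D_{n,j}(u-h\chi_{n,j})+\frac{\mathrm{ex}(\nu)}h
\end{equation}
for minimizing $\mu$, invariant $\nu$ and $h>0$. In particular $\sum_jD_{n,j}(u)\le1/\min\psi$.

For rational $\eta>0$ let $h=a_ne^{-\eta n}$ and
$$\Sigma_{n,\eta}(u)=\sum_j\big(D_{n,j}(u-h\chi_{n,j})-D_{n,j}(u)\big).$$
All terms are non-negative. Let $\mathfrak G$ be the set of $u$ such that, for each $\eta$, $\Sigma_{n,\eta}(u)\le e^{-\eta n/2}$ for all large $n$.

Take $u=u_0+\xi$. Subtracting $h\chi_{n,j}$ translates $\omega_{n,j}$ by $s=e^{-\eta n}$, which multiplies its density by at most $e^s$. Thus $\mathbb E\,D_{n,j}(u-h\chi_{n,j})\le e^s\,\mathbb E\,D_{n,j}(u)$. Summing over $j$,
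$$\mathbb E\,\Sigma_{n,\eta}(u)\le 2e^{-\eta n}/\min\psi.$$
By Markov's inequality and the Borel--Cantelli lemma, $u\in\mathfrak G$ almost surely.

Now let $u\in\mathfrak G$. Choose a rational $0<\eta<\min\{(r'-r)/2,\gamma\}$ and put $\theta=\eta/8$. For $\mu$ and $\cO$ as in the statement, let $d_j=\tilde\mu_\cO(\chi_{n,j})-\tilde\mu(\chi_{n,j})$. At most $C\sharp\cO$ of the $d_j$ are positive, so \eqref{E:conc} gives
$$\sum_jd_j^+\le\Sigma_{n,\eta}(u)+Ce^{\theta n}e^{-r'n}/h\le Ce^{-4\theta n}.$$
Both $\tilde\mu_\cO$ and $\tilde\mu$ give $\psi$ integral $1$, and $\psi$ varies by at most $Ce^{-\gamma n}$ on each support. As $\psi$ is bounded away from $0$,
$$\sum_j|d_j|\le C\Big(\sum_jd_j^++e^{-\gamma n}\Big)\le Ce^{-4\theta n}.$$
The total masses of $\tilde\mu_\cO$ and $\tilde\mu$ differ by $\sum_jd_j$. Dividing by these masses yields \eqref{E:stat}. \qed

\subsubsection{Proof of Proposition \ref{P:bal}}
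We use the following form of the Bressaud--Quas lemma \cite{BQ}.

\begin{lem}[{\cite[Lemma 3.3]{HLMXZ}}]\label{L:BQ}
For every non-empty forward invariant $K\subset X$ and every $k>0$,
$$\lim_{N\to\infty}N^k\min_{\sharp\cO\le N}\sum_{x\in\cO}d(x,K)=0,$$
where $\cO$ ranges over periodic orbits.
\end{lem}

Let $Z$ be the support of an ergodic minimizing measure, $K\subset Z$ a minimal set, and $\mu$ an invariant probability on $K$. By Lemma \ref{L:liv}, $\mu$ is minimizing, and a periodic orbit within distance $\eta$ of $K$ has excess at most $C\eta^\gamma$.

\emph{Uniqueness and dimension.} Apply Proposition \ref{P:random} with $r'=r+1$, and fix $0<\ve<\theta$. For large $n$, Lemma \ref{L:BQ} gives an orbit $\cO_n$ of period at most $e^{\ve n}$ within $e^{-(r+2)n/\gamma}$ of $K$. Then \eqref{E:stat} holds at level $n$ for both $\cO_n$ and $\cO_{n+1}$. So $\mu_{\cO_n}$ converges to every minimizing measure, and $\mu$ is the only one.

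If $y\in\cO_{n+1}$, then $\chi_{n,j}(y)\ge1/C$ for some $j$. Hence
$$\mu_{\cO_{n+1}}(\chi_{n,j})\ge e^{-\theta n}/C>2e^{-3\theta n},$$
and so $\mu_{\cO_n}(\chi_{n,j})>0$. Thus $\cO_{n+1}$ lies within $e^{-n}$ of $\cO_n$. All later orbits therefore lie within $2e^{-n}$ of $\cO_n$, and so does $K=\operatorname{supp}\mu$. The upper box dimension of $K$ is at most $\ve$. Since $\ve$ is arbitrary, \eqref{E:thin} holds.

\emph{Balance.} Let $\rho>r/\gamma$, so that $\rho>1$. Apply Proposition \ref{P:random} with $r<r'<\gamma\rho$ and $n=\lceil b\rceil+2$.

Consider a simple cycle $(Q_i)$ in $G(\rho b)$. Its length is $e^{o(b)}$. Choose $x_i\in Q_i$ with $Tx_i\in Q_{i+1}$. Then $d(Tx_i,x_{i+1})\le\Delta(\rho b)$. By (A2), a periodic orbit $\cO$ follows the $x_i$ within $e^{-\rho b+o(b)}\le e^{-n}$. Its excess is at most $e^{-\gamma\rho b+o(b)}\le e^{-r'n}$, so \eqref{E:stat} applies.

For $Q\in\cP(b)$, add up those $\chi_{n,j}$ whose support meets the closed $e^{-n}$-neighbourhood of $Q$. The sum is $1$ on this neighbourhood. It vanishes on the $e^{-n}$-neighbourhood of $K\setminus Q$, because $e^{-b}>3e^{-n}$. By \eqref{E:stat}, the proportion of time the cycle spends in $Q$ is within $e^{-3\theta n}$ of $\mu(Q)$.

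These proportions are fractions with denominators $e^{o(b)}$, and two distinct such fractions differ by at least $e^{-o(b)}$. So for large $b$ all simple cycles give the same proportion. Every closed walk decomposes into simple cycles, and the proof is complete. \qed

\subsection{Proof of Part II)}
We first compare atoms with label words. Put $a=1/(2\Lambda)$ and $A=3/\lambda$.

\begin{lem}\label{L:lab}
Let $K$ be a minimal set with a labelling, and let $w(n)$ be the number of label words of length $n$. For all large $b$:
\begin{itemize}
\item[(i)] If $(Q_t)$ is a walk in $G(b)$ and $x\in Q_0$, then $T^tx$ and $Q_t$ lie in one atom of $\cP(b-\Lambda t)$ for $0\le t\le b/\Lambda$. They have the same label for $0\le t\le ab$.
\item[(ii)] Let $m=\lfloor(Ab-1)/2\rfloor$. If $x,y\in K$ have equal labels at times $0,\dots,2m$, then $d(T^mx,T^my)\le e^{-b}$.
\end{itemize}
In particular $p(b)\le w(n)$ for $n\ge Ab$.
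\end{lem}

\begin{proof}
The map $T$ sends each atom of $\cP(c)$ into one atom of $\cP(c-\Lambda)$. The first claim of (i) follows by induction on $t$. The second holds because $\cP(b/2)$ refines the labelling for large $b$. In (ii) the orbits are $\delta$-close at times $n_0,\dots,2m-n_0$, and (A1) applies. The last assertion follows from (ii) and $TK=K$.
\end{proof}

Let $K$ be infinite and $\rho$-balanced, with $\rho\ge2$. Fix a labelling; one exists by \eqref{E:thin}. By Lemma \ref{L:lab}(ii), $w(n)$ is unbounded. Fix $b_0$ large and set
$$b_k=\rho^kb_0,\qquad \cP_k=\cP(b_k),\qquad G_k=G(b_k).$$
The numbers $\mu_K(Q)$, $Q\in\cP_k$, are positive rationals. Let $P_k$ be their least common denominator. Then $p(b_k)\le P_k$, and $m_k=P_{k+1}/P_k$ is an integer.

By balance, the length of every closed walk in $G_{k+1}$ is divisible by $P_k$. Since $G_{k+1}$ is strongly connected, its vertices split into $P_k$ \emph{layers}, with every edge going from one layer to the next in cyclic order. Each layer has measure $1/P_k$, so it contains at most $m_k$ atoms. Consequently
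\begin{equation}\label{E:P}
P_k\le p(b_{k+1})\qquad\text{and}\qquad m_k\ge2.
\end{equation}
Indeed, if $m_k=1$ then $G_{k+1}$ is a single cycle and $w(n)$ is bounded.

The layers define factor maps $K\to\mathbb Z/P_k$. Once normalized at a base point they are compatible, by minimality. So $K$ factors onto the infinite odometer $\varprojlim\mathbb Z/P_k$.

Call two walks of equal length a \emph{bubble} if they have the same first vertex and the same last vertex.

\begin{lem}\label{L:bub}
If the two walks of a bubble in $G_{k+2}$ have different labels at time $t$, then they also have different labels at some time $t'\neq t$ with $t'\equiv t\pmod{P_k}$.
\end{lem}

\begin{proof}
Close both walks by the same return path. By balance, they visit each atom of $\cP_{k+1}$ equally often. The atoms in a given layer of $G_{k+1}$ are visited exactly at the times in one residue class modulo $P_k$, and this class is the same for both walks. So along each residue class the two walks read the same multiset of labels.
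\end{proof}

\begin{lem}\label{L:lin}
Let $J=3+\lceil\log_2\rho\rceil$. Then $P_k\le A\rho^{J+2}b_k$ for all $k$.
\end{lem}

\begin{proof}
By Lemma \ref{L:bub}, the labels of an orbit at times $0,\dots,P_k-1$ are determined by its atoms of $\cP_{k+2}$ at the first and last of these times. There are at most $P_{k+2}$ choices for the first atom. The last then lies in a prescribed layer of $G_{k+2}$. Hence
$$w(P_k)\le P_{k+2}\,m_{k+1}.$$
Call $k$ \emph{large} if $P_k\ge Ab_{k+J+1}$. For large $k$, \eqref{E:P} and Lemma \ref{L:lab} give
$$P_{k+J}\le p(b_{k+J+1})\le w(P_k)\le P_{k+2}\,m_{k+1}.$$
Therefore
$$m_{k+1}\ge m_{k+2}\cdots m_{k+J-1}\ge\rho\, m_{k+2}.$$
Suppose that $k$ and $k+1$ are both large. Since $m_{k+1}\ge\rho$, the index $k+2$ is large as well. By induction all later indices are large, and the positive integers $m_{k+1},m_{k+2},\dots$ decrease strictly. This is impossible.

So one of $k$, $k+1$ is not large. In either case $P_k\le Ab_{k+J+2}$.
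\end{proof}

Linear recurrence follows. Given $n$, take the least $k$ with $ab_k\ge n$. By Lemma \ref{L:lab}(i), every label word of length $n$ is read from all points of some atom of $\cP_k$. An orbit segment with more than $p(b_{k+1})$ points contains a closed walk in $G_{k+1}$, and by balance this walk visits every atom of $\cP_k$. Finally $p(b_{k+1})\le P_{k+1}\le Cn$.

It remains to bound $\rho$ from below. We may assume $\rho\le3$. The \emph{width} of a bubble with unequal label sequences is the distance between the first and last times at which the labels differ. Let $\ell_k$ be the least width of such a bubble in $G_{k+1}$.

\begin{lem}\label{L:two}
If $m_k=2$, then $\ell_k\le P_k-ab_{k+1}$ and $\ell_{k+1}\ge\ell_k+P_k$.
\end{lem}

\begin{proof}
Each layer of $G_{k+1}$ has at most two atoms. Since $w(n)$ is unbounded, some atom $Q^*$ has two successors, and these fill the next layer.

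Take two bi-infinite walks in $G_{k+1}$ that are always in the same layer. Let $s$ be a time at which this layer contains $Q^*$, and restrict the walks to the window $(s,s+P_k]$. Both restrictions can be preceded by $Q^*$. At time $s+P_k$ they either coincide, or one of them is at $Q^*$ and can join the other at the next step. So they extend to a bubble with no new label differences.

It follows that the label differences in such a window, if there are any, span a distance at least $\ell_k$. By Lemma \ref{L:lab}(i) they all occur after time $s+ab_{k+1}$. Some pair of walks does have a difference, again because $w(n)$ is unbounded. This proves the first inequality.

Now take a bubble in $G_{k+2}$ whose first label difference is at time $t_0$. Project it to $G_{k+1}$ and extend both walks in the same way in both directions. The window containing $t_0$ contains a difference at a time $t_1$ with $t_0+\ell_k\le t_1<t_0+P_k$. By Lemma \ref{L:bub} there is another difference at a time congruent to $t_1$ modulo $P_k$. It is later than $t_1$, because $t_1-P_k<t_0$. So the width is at least $\ell_k+P_k$.
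\end{proof}

Suppose that $m_k=\dots=m_{k+i}=2$. By Lemma \ref{L:two}, the quantity $P_j-\ell_j$ does not increase for $k\le j\le k+i$. Using also Lemma \ref{L:lin}, with $J\le5$,
$$a\,2^{i+1}b_k\le ab_{k+i+1}\le P_{k+i}-\ell_{k+i}\le P_k\le3^7Ab_k.$$
Thus at most $I=\lfloor\log_2(2\cdot3^8\Lambda/\lambda)\rfloor$ consecutive $m_j$ equal $2$. Any $I+1$ consecutive $m_j$ therefore have product at least $3\cdot2^I$. Since $P_k\le C\rho^k$, we obtain
$$\rho\ge2\,(3/2)^{1/(I+1)}.$$
This also excludes infinite $\rho$-balanced sets with $\rho<2$, since they would be $2$-balanced. \qed

\subsection{Proof of Part III)}
We use a simple observation. Let $\phi$ be a bounded Borel function and $E$ a Borel set, and suppose that
$$\Big|\sum_{i<n}\phi(T^ix)\Big|\le c\,\big(1+\sharp\{i<n:T^ix\in E\}\big)\quad\text{for all }x,n.$$
Integrating and dividing by $n$, we get for every invariant probability $\nu$
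\begin{equation}\label{E:cut}
|\nu(\phi)|\le c\,\nu(E).
\end{equation}

\begin{prop}\label{P:hide}
Let $K$ be $\rho$-balanced and $\gamma\rho<\alpha\le1$. There is $C$ such that, for all $u\in C^{0,\alpha}(X)$ and all invariant probabilities $\nu$,
$$|\nu(u)-\mu_K(u)|\le C[u]_\alpha\int d(x,K)^\gamma\,d\nu(x).$$
\end{prop}

\begin{proof}
Normalize $[u]_\alpha\le1$, and fix a large integer $b_0$. For integers $b\ge b_0$, let $u_b$ be the function on $K$ equal on each atom of $\cP(b)$ to the $\mu_K$-average of $u$ over that atom. Put
$$\phi_{b_0}=u_{b_0}-\mu_K(u),\qquad \phi_b=u_b-u_{b-1}\quad(b>b_0).$$
Then $\mu_K(\phi_b)=0$, and $u-\mu_K(u)=\sum_b\phi_b$ on $K$. By \eqref{E:thin}, $\|\phi_b\|_\infty\le e^{-\alpha b+o(b)}$, uniformly in $u$.

By balance, $\phi_b$ sums to zero along every closed walk in $G(\rho b)$. Its sum along an arbitrary walk is therefore at most $p(\rho b)\|\phi_b\|_\infty$ in absolute value.

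Let $\pi:X\to K$ be a Borel nearest-point map, and put $\ve_b=\frac12e^{-\rho b-\Lambda}$. If $d(x,K)\le\ve_b$, then
$$d(T\pi x,\pi Tx)\le2e^\Lambda d(x,K)\le e^{-\rho b}.$$
So the atoms of $\pi x$ and $\pi Tx$ form an edge of $G(\rho b)$. Cutting an orbit after each visit to $E_b=\{d(\cdot,K)>\ve_b\}$ thus splits its projection into walks. By \eqref{E:cut} and Markov's inequality,
$$|\nu(\phi_b\circ\pi)|\le p(\rho b)\|\phi_b\|_\infty\,\nu(E_b)\le e^{-(\alpha-\gamma\rho)b+o(b)}\int d(x,K)^\gamma\,d\nu.$$
These bounds are summable in $b$. To finish, note that $|u-u\circ\pi|\le d(\cdot,K)^\alpha\le Cd(\cdot,K)^\gamma$.
\end{proof}

Let $\psi=1-\kappa\,d(\cdot,K)^\gamma$. Then $\mu_K(\psi)=1$, and for every invariant $\nu$
$$\nu(u)-\mu_K(u)\,\nu(\psi)\ge\big(\kappa\,\mu_K(u)-C[u]_\alpha\big)\int d(x,K)^\gamma\,d\nu.$$
The integral is positive unless $\nu=\mu_K$, since $K$ is uniquely ergodic. This proves Part III). \qed

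\subsection{Proof of Part IV)}
Let $Y$ be the minimal subshift generated by the primitive substitution
$$\sigma(0)=00011,\qquad\sigma(1)=00101.$$
Call the words of $Y$ \emph{legal}. As for any primitive substitution, their number grows at most linearly with the length.

In a concatenation of $\sigma(0)$ and $\sigma(1)$, the word $100$ occurs exactly at the block boundaries, its first letter being the last letter of a block. If $Y$ were periodic, its least period would thus be a multiple of $5$, and desubstitution would give a smaller period. So $Y$ is infinite.

\begin{lem}\label{L:sub}
All periodic sequences whose words of length $125n$ are legal have the same frequencies of words of length $n$.
\end{lem}

\begin{proof}
Put $L_1=8$ and $L_{k+1}=5L_k+1$, so that $L_k\le2\cdot5^k$. We claim that a bi-infinite sequence $y$ whose $L_k$-words are legal is a concatenation of $\sigma^k(0)$ and $\sigma^k(1)$.

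For $k=1$, every $7$-word of $y$ contains $100$, and each occurrence of $100$ extends to $1\sigma(c)00$ for a letter $c$. This proves the first case. If the $L_{k+1}$-words of $y$ are legal, write $y=\sigma(y')$ up to a shift. For an $L_k$-word $v$ of $y'$, the word $1\sigma(v)$ is legal and begins with $100$. It is therefore aligned with the blocks of $Y$, and $v$ is legal. The claim follows by induction.

Let $k\ge2$ be least with $n\le2\cdot5^{k-2}$. Then $L_k\le125n$, so the sequences in the lemma are concatenations of blocks $\sigma^k(c)$. Both $\sigma^{k-1}(0)$ and $\sigma^{k-1}(1)$ begin with $\sigma^{k-2}(00)$, whose length is at least $n$. Hence the number of occurrences of a given $n$-word starting in a block $\sigma^{k-1}(c)$ depends only on $c$. Each block $\sigma^k(c)$ consists of three copies of $\sigma^{k-1}(0)$ and two of $\sigma^{k-1}(1)$. So the frequencies are the same for all these sequences.
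\end{proof}

\emph{The doubling map.} Let $K$ be the set of points whose binary expansions are right halves of sequences of $Y$. No legal word has four equal consecutive digits. Hence two points of $K$ whose expansions first differ at place $n$ are at distance comparable to $2^{-n}$. So $K$ has box dimension zero, and $\cP(b)$ lies between the cylinder partitions of lengths $b/\log2\pm O(1)$. A closed walk in $G(\rho b)$ spells a periodic sequence whose words of length $\rho b/\log2-O(1)$ are legal. By Lemma \ref{L:sub}, $K$ is $\rho$-balanced for every $\rho>125$.

\emph{A general horseshoe.} Let $K_0\subset H$ correspond to $Y$, and put $K=\bigcup_{0\le i<q}T^iK_0$. This is an infinite minimal set. Label a point of $K_0$ by its zeroth symbol, and a point of $T^iK_0$ by $*_i$ for $0<i<q$. By uniform continuity of the conjugacy, this is a labelling.

The label sequences are those of $Y$ with $*_1\cdots*_{q-1}$ inserted after each symbol. So Lemma \ref{L:sub} holds for them with some constant $R$ in place of $125$. By Lemma \ref{L:lab}(ii), $K$ has box dimension zero.

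Let $\rho\ge\max\{RA/a,\,1+\Lambda A\}$, and let $(Q_t)$ be a closed walk in $G(\rho b)$. By Lemma \ref{L:lab}(i), its label words of length at most $RAb$ occur in $K$. Take $m$ as in Lemma \ref{L:lab}(ii). By both parts of that lemma, the atom of $\cP(b)$ containing $Q_{t+m}$ is a fixed function of the labels of $Q_t,\dots,Q_{t+2m}$. The frequencies of these label words do not depend on the walk. So $K$ is $\rho$-balanced. \qed

\subsection{Proof of Corollary \ref{C:thr}}
For (b), put $\alpha=\min(r,1)$ and choose an infinite $\rho$-balanced set $K$ with $\gamma\rho<\alpha$. The condition in Part III) defines an open subset of $C^{0,\alpha}(X)$ containing the constant $1$. It therefore defines a non-empty open subset of every smoother class, the analytic one included.

For (a), Part I) shows that a prevalent $u$ has a periodic minimizing measure. Let $\mathfrak P$ be the open set of $u$ having a neighbourhood on which one periodic measure is the only minimizing measure. To see that $\mathfrak P$ is prevalent we use the standard locking argument; compare \cite{YH,BZ} and \cite[Proposition 4.1]{HLMXZ}.

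Fix a periodic orbit $\cO$, and let $E=\{d(\cdot,\cO)\ge\ve\}$ with $\ve$ small. An orbit segment outside $E$ stays $\ve$-close to the orbit of a single point of $\cO$. By (A1), the sum of $h-\mu_\cO(h)$ along it is at most $C[h]_\gamma$ in absolute value. So \eqref{E:cut} gives
$$|\nu(h)-\mu_\cO(h)|\le C[h]_\gamma\,\nu(E)\qquad\text{for all }h\in C^{0,\gamma}(X).$$
In particular $\nu(E)>0$ for $\nu\ne\mu_\cO$.

Let $\varphi\ge0$ be smooth and vanish exactly on $\cO$. Suppose that $\mu_\cO$ is minimizing for $u$, and let $t>0$. For a perturbation $h$, put $c=\mu_\cO(h)/\mu_\cO(\psi)$. The function $u+t\varphi+h-(\beta(u)+c)\psi$ has zero integral for $\mu_\cO$. Its integral for $\nu$ is at least
$$\big(t\inf_E\varphi-C[h-c\psi]_\gamma\big)\,\nu(E).$$
This is positive for small $h$ and $\nu\neq\mu_\cO$, so $u+t\varphi\in\mathfrak P$.

Thus the closed set of $u\notin\mathfrak P$ for which $\mu_\cO$ is minimizing meets each line parallel to $\varphi$ at most once, and is shy. By (A1) there are only countably many periodic orbits. Hence $\mathfrak P$ is prevalent, and so dense. \qed

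\section{Discussions on $C^\infty$ observables and constant weight}\label{S:disc}

Part I) concerns finite $r$, because its bound on $\rho$ grows with $r$. In $C^\infty$ it still yields the analogue of Morris's theorem.

\begin{prop}
For every H\"older weight, all minimizing measures of a generic $u\in C^\infty(M)$ have zero entropy.
\end{prop}

\begin{proof}
By (A1) the natural extension of $T$ is expansive, so entropy is upper semicontinuous. Hence the set of $u$ all of whose minimizing measures have entropy less than $1/k$ is open in $C^0(M)$. A balanced set has zero entropy, being periodic or linearly recurrent. By Part I), this open set is therefore dense in $C^r(M)$ for each integer $r\ge1$. So its smooth elements are open and dense in $C^\infty(M)$. Intersect over $k$.
\end{proof}

For a Lipschitz weight, and in particular for $\psi=1$, Corollary \ref{C:thr}(a) gives periodicity for $1\le r<\rho_*(T)$. This range includes $C^2$. Corollary \ref{C:thr}(b) never applies to such weights. Theorem \ref{T:main} reduces what remains of the Yuan--Hunt conjecture to the following question, which we leave open.

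\begin{ques}
Let $T$ be a smooth Axiom A diffeomorphism, $\psi=1$ and $\rho_*(T)\le r<\infty$. Is the set of $u\in C^r(M)$ minimized on an infinite balanced set shy?
\end{ques}

By Theorem B, a positive answer must use more about the weight than its H\"older continuity.

\appendix
\section{A Liv\v{s}ic-type lemma}\label{S:app}

The following is usually deduced from the Ma\~n\'e--Conze--Guivarc'h--Bousch lemma, which is a hypothesis in \cite{HLMXZ}. We include a proof from (A1) and (A2).

\begin{lem}\label{L:liv}
Let $u,\psi\in C^{0,\gamma}(X)$ and $g=u-\beta(u)\psi$. Let $Z$ be the support of an ergodic minimizing measure $\mu$. Then $g=v\circ T-v$ on $Z$ for some $v\in C^{0,\gamma}(Z)$.

Consequently, every invariant probability on $Z$ is minimizing, and a periodic orbit within distance $\eta$ of $Z$ has excess at most $C\eta^\gamma$.
\end{lem}

\begin{proof}
Write $S_ng=\sum_{i<n}g\circ T^i$, and let $\delta_1=\delta/\max(1,L)$. Suppose $d(y,T^ny)<\delta_1$. By (A2) the segment is shadowed by a point $z=T^nz$, and $S_ng(z)\ge0$ by the definition of $\beta(u)$. By (A1) the distances between the two orbits decay geometrically away from the ends. Hence
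\begin{equation}\label{E:low}
S_ng(y)\ge-Cd(y,T^ny)^\gamma.
\end{equation}

Since $\mu(g)=0$, Atkinson's theorem \cite{At}, applied in the natural extension, shows that $\mu$-almost every $y$ admits $n_k\to\infty$ with $T^{n_k}y\to y$ and $S_{n_k}g(y)\to0$. Choose $x$ with dense orbit in $Z$, all of whose iterates have this property.

Let $y$ be such an iterate, with $d(y,T^ny)<\delta_1$. For large $k$, \eqref{E:low} gives
$$S_{n_k}g(y)\ge S_ng(y)-Cd(T^ny,T^{n_k}y)^\gamma.$$
Letting $k\to\infty$ yields $S_ng(y)\le Cd(y,T^ny)^\gamma$. So $v(T^mx)=S_mg(x)$ is well defined and $\gamma$-H\"older at distances below $\delta_1$. It extends to the required function on $Z$.

The first consequence is immediate. For the second, choose $x_i\in Z$ within $\eta$ of the successive points $y_i$ of the periodic orbit. Then $d(Tx_i,x_{i+1})\le(1+e^\Lambda)\eta$, and
$$\sum_ig(y_i)\le\sum_i\big(v(Tx_i)-v(x_{i+1})+C\eta^\gamma\big).$$
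The right side is at most $C\eta^\gamma$ times the period.
\end{proof}

\end{document}
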